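\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
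\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\begin{document}

\title[Zimmer's conjecture without property (T)]{Zimmer's conjecture without property (T): slow representations and rank-one factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the finiteness assertion of Zimmer's conjecture for smooth volume-preserving actions of every irreducible lattice in a higher-rank semisimple Lie group with finite center and no compact factors. The new cases are those with a factor of real rank one, such as lattices in $\SL(2,\R)\times\SL(2,\R)$ or $\SO(n,1)\times\SO(n,1)$. For these examples both property (T) and cocycle superrigidity fail. We replace the first by a uniform spectral gap for unitary representations whose orbits span few dimensions, and the second by an entropy argument. The spectral gap also shows that all these lattices have property $(\tau)$ with respect to all subgroups of finite index.
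\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation}
The following two cases illustrate our main result. Manifolds that carry an action are always closed and connected.

\begin{theorem}\label{sample}\
\begin{enumerate}
\item[(a)] Let $\Gamma$ be an irreducible lattice in $\SL(2,\R)\times\SL(2,\R)$. If no finite-index subgroup of $\Gamma$ maps densely to $\SO(3)$, then every area-preserving $C^\infty$ action of $\Gamma$ on a surface has finite image.
\item[(b)] Let $\Gamma$ be an irreducible lattice in $\SO^\circ(n,1)\times\SO^\circ(n,1)$, $n\ge4$. Every volume-preserving $C^\infty$ action of $\Gamma$ in dimension less than $n$ has finite image. If $\Gamma$ is non-uniform, this also holds in dimension $n$.
\end{enumerate}
\end{theorem}

Rotations of $S^2$ explain the hypothesis in (a). The dimension in (a) is optimal, since $\Gamma$ acts through one factor on the compact quotients of $\SL(2,\R)$.

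These lattices satisfy Margulis's superrigidity theorem, so Zimmer's prediction makes sense for them. However, they act properly on Hilbert spaces, so every argument based on property (T) breaks down.

\subsection{History and background}
Zimmer conjectured that a higher-rank lattice has no interesting volume-preserving action in dimensions where it has no interesting linear representation. His evidence had two parts. Cocycle superrigidity gives a measurable invariant metric \cite{Zbook}, and property (T) then gives discrete spectrum \cite{Z91}. Both parts apply when every simple factor of the ambient group has real rank at least $2$, and the conjecture is usually stated with that hypothesis.

Under the same hypothesis, Brown, Fisher and Hurtado \cite{BFH22,BFH20,BFH26} proved finiteness of low-dimensional actions, with the conjectured bounds for many groups. An, Brown and Zhang \cite{ABZ} added many non-split groups. The main dynamical theorem of \cite{BFH26}, its Theorem D, does allow rank-one factors. The finiteness theorems there do not, because they also use strong property (T) and cocycle superrigidity. Very recently Lee and Miller \cite{LM} proved that a smooth action of a Kazhdan group with an invariant measure and a measurable invariant metric is isometric. This settles the smooth volume-preserving conjecture when all factors have higher rank.

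Much less is known for lattices without property (T). Actions on the circle were treated by Ghys \cite{Ghys}. For non-uniform lattices on surfaces there are theorems of Polterovich \cite{Pol} and of Franks and Handel \cite{FH}, which rely on distorted elements.

\subsection{Critical dimensions and general result}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Let $n(G)$ be the least dimension of a nontrivial real representation of its Lie algebra. For a lattice $\Gamma\subset G$, let $d(\Gamma)\le\infty$ be the least positive dimension of a homogeneous space of a compact Lie group to which $\Gamma$ maps with dense image.

Suppose $\Gamma$ is irreducible and $G$ has real rank at least $2$. By Margulis's theorems \cite{Mar}, $d(\Gamma)=\infty$ if $\Gamma$ is non-uniform. They also give $d(\Gamma)\ge d(G)$ in all cases, where $d(G)$ is the least dimension of a nontrivial homogeneous space of a compact form of a simple factor of the complexification of $G$. These numbers are tabulated in \cite[Appendix A]{BFH26}.

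\begin{maintheorem}\label{A}
Let $G$ be as above, of real rank at least $2$, and let $\Gamma\subset G$ be an irreducible lattice. Let $\Gamma$ act on $M$ by $C^\infty$ diffeomorphisms preserving a smooth volume. Suppose that $\dim M<d(\Gamma)$, and that either $\dim M<n(G)$ or $\dim M=2$. Then the action has finite image.
\end{maintheorem}

In particular the image is finite when $\dim M<\min(n(G),d(G))$, which is Zimmer's bound. Theorem \ref{sample} is a special case. For simple $G$, Theorem \ref{A} follows from \cite[Theorem 1.6]{LM}. \emph{From now on we assume that $G$ has at least two simple factors}, of any ranks.

We make no claim about actions without an invariant measure. Nor do we construct a smooth invariant metric when $d(\Gamma)\le\dim M<n(G)$.

\subsection{A substitute for property (T)}
We call a unitary representation of $\Gamma$ \emph{slow} if, roughly, most translates of a vector by elements of length at most $t$ lie near a subspace of dimension $e^{o(t)}$. See Definition \ref{slow}. Finite-dimensional representations are slow.

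\begin{maintheorem}\label{B}
Let $\Gamma\subset G$ be an irreducible lattice with finite generating set $S$.
\begin{enumerate}
\item There is $\kappa>0$ such that $\max_{s\in S}\|\pi(s)v-v\|\ge\kappa\|v\|$ for every slow representation $\pi$ without nonzero invariant vectors and every vector $v$.
\item Every slow representation is a Hilbert direct sum of finite-dimensional representations.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{tau}
The trivial representation of $\Gamma$ is isolated among its finite-dimensional unitary representations. In particular, the Cayley graphs of all finite quotients of $\Gamma$ form a family of expanders.
\end{corollary}

Lubotzky and Zimmer \cite{LZ} introduced these properties and established them when some factor of $G$ is Kazhdan. Clozel \cite{Clo} proved expansion for congruence quotients. To our knowledge the general case was open; see the discussions in \cite{KeSa,BGL}. Our proof does not use the congruence subgroup property.

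\subsection{Proof of Theorem \ref{A}}
Theorem \ref{A} follows at once from the next two results. Lyapunov exponents of a $\Gamma$-invariant measure are defined in Section \ref{susp}.

\step{Step 1: Vanishing of exponents}
The first result replaces cocycle superrigidity.

\begin{maintheorem}\label{C}
Let an irreducible lattice $\Gamma\subset G$ act on $M$ by volume-preserving $C^\infty$ diffeomorphisms. If $\dim M<n(G)$ or $\dim M=2$, then almost every ergodic component of the volume has vanishing exponents.
\end{maintheorem}

\step{Step 2: Finiteness}
The second result is deduced from Theorem \ref{B}. It needs no invariant volume, and for non-uniform lattices it holds in every dimension.

\begin{maintheorem}\label{D}
Let an irreducible lattice $\Gamma\subset G$ act on $M$ by $C^2$ diffeomorphisms, preserving a Borel probability measure with vanishing exponents. If $\dim M<d(\Gamma)$, then the action has finite image.
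\end{maintheorem}

\section{Standing hypotheses and outline of proof}

\subsection{Reductions and notation}
After passing to a finite cover, we assume that $G$ is the direct product of its simple factors. We write $G=G_1\times G_2$ for a splitting with both factors nontrivial, and $g=(g_1,g_2)$. Fix a split Cartan subgroup $A$ and put $A_i=A\cap G_i$. Let $|g|$ be the distance from $g$ to the identity in a right-invariant Riemannian metric. Let $m$ be the Haar probability measure on $G/\Gamma$, and put $d=\dim M$. For an invertible linear map $L$ between Euclidean spaces put
\[
\ell(L)=\log\max(\|L\|,\|L^{-1}\|).
\]

Identify $G/\Gamma$ with a Borel fundamental domain $\cF$. We take $\cF$ relatively compact if $\Gamma$ is uniform, and inside a Siegel fundamental set otherwise. The return cocycle $\beta(g,y)\in\Gamma$ is defined by $gy\beta(g,y)^{-1}\in\cF$. By \cite[\S5]{BFH26}, its word length satisfies
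\begin{equation}\label{height}
\len\beta(g,y)\le C\bigl(1+|g|+\hgt(y)\bigr)\quad\text{with }\hgt\in L^1(m).
\end{equation}

We use the following known spectral gap for the single space $G/\Gamma$. See \cite[Theorem 1.12]{KM99}, \cite{Clo}, \cite{KeSa} and \cite[\S4.3]{BFH26}; for the last sentence see \cite[\S2.4]{KM96}.

\begin{theorem}\label{basegap}
No simple factor of $G$ has almost invariant vectors in $L^2_0(G/\Gamma)$. Consequently there are $c>0$ and an $L^2$-Sobolev norm $\|\cdot\|_*$ such that $|\langle g\psi,\psi\rangle|\le e^{-c|g|}\|\psi\|_*^2$ for all $g\in G$ and all smooth vectors $\psi\in L^2_0(G/\Gamma)$.
\end{theorem}

\subsection{Induced actions}\label{susp}
Let $X=(G\times M)/\Gamma$. Measurably $X=\cF\times M$, with action $g(y,z)=(gy,\beta(g,y)z)$. For $x=(y,z)$ write $D_xg=D_z\beta(g,y)$ for the fiberwise derivative. By \eqref{height}, the logarithm of the fiberwise $C^k$ norm of $g$ is integrable for each $k$ up to the regularity of the action.

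A $\Gamma$-invariant probability measure $\nu$ on $M$ gives the $G$-invariant measure $\mu=m\times\nu$. Put
\[
\mathcal L(g)=\int\ell(D_xg)\,d\mu(x).
\]
We say that $\nu$ has \emph{vanishing exponents} if $\mathcal L(a^n)=o(n)$ for all $a\in A$.

If $\nu$ is ergodic, then $\mu$ is $A$-ergodic by the Howe--Moore theorem. The fiberwise tangent bundle then has an Oseledets splitting $\bigoplus E^\chi$, indexed by homomorphisms $\chi\colon A\to\R$. In this case the exponents vanish exactly when all $\chi$ are zero.

\subsection{Outline of proof and comparison with earlier work}
To prove Theorem \ref{B} we estimate one Hilbert--Schmidt norm in two ways. Suppose a vector is almost invariant under $G_1$ and is moved by $G_2$. Its $G_2$-translates of length $O(t)$ contain $e^t$ orthonormal vectors, all equally close to being $G_1$-invariant. Positivity of kernels and Theorem \ref{basegap} leave room for only $e^{\eps t}$ such vectors in a slow representation. Playing multiplicity against a trace bound is the method of Sarnak and Xue \cite{SX}; compare \cite{KeSa}. Spectral projections for one factor of a product are also central in \cite{BGL}.

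For Theorem \ref{D} we show that the representation on the frame bundle is slow. This recovers Zimmer's discrete spectrum theorem \cite{Z91} without property (T). An argument of ``no small subgroups'' type then produces a finite orbit, and Thurston's stability theorem finishes the proof.

For Theorem \ref{C}, Zimmer's superrigidity argument applies to $G_1$ when $G_2$ is ergodic on $X$. Ergodicity can fail, as it does when $M$ is a compact quotient of $G_1$. Section \ref{secfactor} shows that failure forces $M$ to have large dimension. The idea that neutral directions produce symmetries of unstable leaves is due to Katok and Spatzier \cite{KSp}; see also \cite{ABZ}. Their arguments need bounded distortion in the neutral direction. We have only subexponential distortion, and we treat it as a source of noise with small entropy.

\section{Slow representations}

Let $(\pi,H)$ be a unitary representation of $\Gamma$. The induced representation of $G$ acts on $\cH=L^2(\cF;H)$ by $(g\Phi)(gy)=\pi(\beta(g,y))\Phi(y)$. Its $G$-invariant vectors are the constant functions with values in $H^\Gamma$.

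\begin{definition}\label{slow}
A vector $v\in H$ is \emph{slow} if for every $\eps>0$ and all large $t$ there is a subspace $W\subset H$ with $\dim W\le e^{\eps t}$ such that
\[
\int_\cF\dist\bigl(\pi(\beta(g,y))v,W\bigr)^2\,dm(y)\le\eps\qquad\text{whenever }|g|\le t.
\]
The representation is \emph{slow} if all its vectors are.
\end{definition}

Slow vectors form a closed subspace. By taking sums, tensor products and orthogonal projections of the spaces $W$, one sees that slow representations are closed under direct sums, tensor products, conjugates and subrepresentations. Finite sums $\sum\psi_iv_i$ with bounded scalar functions $\psi_i$ are dense in $\cH$. So if $\pi$ is slow and $\Phi\in\cH$, then for every $\eps>0$ and all large $t$ there is $W$ with
\begin{equation}\label{slowind}
\dim W\le e^{\eps t},\qquad \dist\bigl(g\Phi,L^2(\cF;W)\bigr)\le\eps\quad\text{for all }|g|\le t.
\end{equation}

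For $i=1,2$, choose a smooth, symmetric, compactly supported probability density on $G_i$ that is positive at the identity. Let $p_i$ be its convolution square and let $P_i$ be the associated averaging operator. In any unitary representation $P_1$ and $P_2$ commute and $0\le P_i\le1$. By Theorem \ref{basegap}, there is $\theta<1$ with $\|P_i\|\le\theta$ on $L^2_0(G/\Gamma)$.

\begin{proposition}\label{key}
There is $\lambda>0$ with the following property. For every slow $\pi$, the group $G_2$ acts trivially on the spectral subspace $V\subset\cH$ of $P_1$ for the interval $[1-\lambda,1]$. The same holds with the indices exchanged.
\end{proposition}

\begin{proof}
The constants $C_1,\dots,C_4$ below do not depend on $\pi$. The space $V$ is $G_2$-invariant. Suppose some simple factor of $G_2$ acts nontrivially on it.

\step{Many orthogonal vectors}
That factor contains one-parameter subgroups with $a^tu^sa^{-t}=u^{e^ts}$; we fix one such pair for each factor. By the Howe--Moore theorem, $V$ has a nonzero invariant subspace without $u$-fixed vectors. On this subspace the group $\{a^tu^s\}$ acts as a sum of copies of its standard representations on $L^2(\R_\pm)$, where $u^s$ is multiplication by $e^{is\omega}$. Taking the normalized indicator function of an interval of length $2\pi$, we find $\Phi\in V$ such that the vectors $u^j\Phi$, $j\in\Z$, are orthonormal.

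For large $t$ and $0\le j<e^t$, put
\[
\Phi_j=g_j\Phi,\qquad g_j=a^{-t}u^j=u^{je^{-t}}a^{-t}.
\]
These vectors are orthonormal and lie in $V$, and $|g_j|\le C_1t$.

Let $\rho_t$ be the uniform probability density on the ball of radius $e^{-C_2t}$ in $G_2$, so that $\rho_t\le e^{C_3t}$. We use the same symbol for its averaging operator. We choose $C_2$ so large that the conjugates of this ball by the $g_j^{-1}$ shrink uniformly to the identity as $t\to\infty$. Then $\|\rho_t\Phi_j-\Phi_j\|\to0$ uniformly in $j$.

Each function $\|\Phi_j(\cdot)\|$ has the same distribution as $\|\Phi(\cdot)\|$. By this and \eqref{slowind}, there are a relatively compact set $\Omega\subset\cF$, independent of $t$, and a subspace $W$ with $\dim W\le e^{t/4}$ such that the orthogonal projection $J$ onto $L^2(\Omega;W)$ satisfies $\|J\Phi_j-\Phi_j\|\le1/4$ for all $j$. So for large $t$ we have $|\langle\rho_tJ\Phi_j,\Phi_j\rangle|\ge1/2$. If $\Pi$ is the projection onto $V$, it follows that $\|\Pi\rho_tJ\|_\HS^2\ge e^t/4$. By the definition of $V$, for every integer $R\ge1$,
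\begin{equation}\label{lower}
\|P_1^R\rho_tJ\|^2_\HS\ge\tfrac14(1-\lambda)^{2R}e^t.
\end{equation}

\step{Comparison with $G/\Gamma$}
The operator $P_1^R\rho_t$ is convolution with the probability density $F=p_1^{*R}\otimes\rho_t$ on $G$. Its kernel on $\cF\times\cF$, and the kernel of the same convolution on $L^2(G/\Gamma)$, are
\[
k(y',y)=\sum_{\gamma\in\Gamma}F(y'\gamma y^{-1})\pi(\gamma),\qquad k_0(y',y)=\sum_{\gamma\in\Gamma}F(y'\gamma y^{-1}).
\]
Since $F\ge0$, we have $\|k(y',y)\|\le k_0(y',y)$. Hence
\[
\|P_1^R\rho_tJ\|_\HS^2\le\dim W\int_\Omega\|k_0(\cdot,y)\|_2^2\,dm(y).
\]
Now $k_0(\cdot,y)=P_1^{R-1}q_y$, where $q_y(y')=\sum_\gamma(p_1\otimes\rho_t)(y'\gamma y^{-1})$. For $y\in\Omega$ the function $q_y$ is a probability density on $G/\Gamma$ bounded by $C_\Omega e^{C_3t}$. Therefore
\[
\|k_0(\cdot,y)\|_2^2\le1+\theta^{2R-2}C_\Omega e^{C_3t}.
\]
Fix $C_4$ with $\theta^{2C_4}e^{C_3}<1$ and take $R=\lceil C_4t\rceil$. For large $t$ we obtain $\|P_1^R\rho_tJ\|_\HS^2\le2e^{t/4}$. This contradicts \eqref{lower} if $(1-\lambda)^{2C_4}>e^{-1/2}$.
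\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\pi$ be slow with $H^\Gamma=0$. By Proposition \ref{key}, the joint spectral subspace of $(P_1,P_2)$ for $[1-\lambda,1]^2$ consists of $G$-invariant vectors, so it is zero. Thus $P=P_1P_2$ satisfies
\begin{equation}\label{gap}
\|P\|\le1-\lambda\quad\text{on }\cH.
\end{equation}
Almost invariant vectors for $\pi$ would induce almost invariant vectors in $\cH$, so $\pi$ has none. The constant $\kappa$ can be chosen uniformly because a direct sum of slow representations is slow. This proves (1).

For (2) it suffices to find a nonzero finite-dimensional subrepresentation in every nonzero slow $\pi$. Suppose there is none. Then the slow representation $\pi\otimes\bar\pi$ on Hilbert--Schmidt operators has no invariant vectors, so \eqref{gap} holds for it.

Let $v$ be a unit vector and let $\Phi$ be the constant function $v\otimes\bar v$. The operator $P^n$ averages over elements with $|g|\le Cn$. Choose $W$ as in Definition \ref{slow} for $t=Cn$, and let $\Phi_W$ be the constant function whose value is the projection onto $W$. Then $\langle P^n\Phi,\Phi_W\rangle\ge1-\eps$ and $\|\Phi_W\|^2=\dim W\le e^{\eps Cn}$. For small $\eps$ and large $n$ this contradicts \eqref{gap}.
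\end{proof}

Corollary \ref{tau} is the case of finite-dimensional $\pi$.

\section{Invariant measures with vanishing exponents}

In this section we prove Theorem \ref{D}. Let $\nu$ be an invariant probability measure with vanishing exponents for a $C^2$ action. On the frame bundle $\Fr(M)$, let $\tilde\nu$ be the measure obtained by integrating the fiberwise Haar measure of $\GL(d,\R)$ against $\nu$. It is $\Gamma$-invariant. We embed $M$ in a Euclidean space and use the induced metrics on $M$ and on $\Fr(M)\subset(TM)^d$.

\subsection{Discrete spectrum on the frame bundle}

\begin{lemma}\label{frames}
The representation of $\Gamma$ on $L^2(\Fr(M),\tilde\nu)$ is slow.
\end{lemma}

\begin{proof}
It suffices to treat a compactly supported Lipschitz function $\psi$. Fix $\eps>0$ and a basis $e_1,\dots,e_r$ of the Lie algebra of $A$.

Let $T$ be large. By the Cartan decomposition, every $g$ with $|g|\le t$ is a product $g^{(N)}\cdots g^{(1)}$ with $N\le Ct/T+3$. Here all factors are of the form $\exp(\pm Te_i)$, except for three that lie in a compact set depending on $T$. As the exponents vanish, we can fix $T$ so that $\sum_j(1+\mathcal L(g^{(j)}))\le\eps^2t$ for all large $t$.

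For $(y,z)\in X$, write $h=\beta(g,y)=h_N\cdots h_1$ by the cocycle identity, and put $z_j=h_j\cdots h_1z$. Call $(y,z)$ \emph{good} if
\[
\sum_j\bigl(1+\ell(D_{z_{j-1}}h_j)\bigr)\le\eps t\qquad\text{and}\qquad\max_j\|h_j^{\pm1}\|_{C^2}\le e^{\eps t}.
\]
The first condition fails on a set of measure at most $\eps$, by Markov's inequality. By \eqref{height}, the second fails on a set of measure at most $N\cdot m\{\hgt\ge\eps t/C-C_T\}$, which tends to $0$. So for large $t$ the good set has measure at least $1-2\eps$.

Let $(y,z)$ be good. Apply the chain rule to $h_N^{-1},\dots,h_1^{-1}$ in turn. It shows that on the ball of radius $e^{-3\eps t}$ about $hz$, the first and second derivatives of $h^{-1}$ are at most $e^{5\eps t}$. Indeed, the images of this ball have radius at most $e^{-2\eps t}$. On them the derivative of each factor differs by at most $1$ from its value on the orbit of $z$.

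The frames of $\supp\psi$ over $z$ are sent by $h$ to frames with $\ell\le\eps t+C_\psi$. Partition the set of all such frames into $e^{C\eps t}$ Borel cells of diameter at most $e^{-20\eps t}$, where $C$ depends only on $d$. Let $W$ be the span of their indicator functions. It does not depend on $g$ or $y$.

Fix $y$, and consider the cells that contain the $h$-image of a frame of $\supp\psi$ over a good point. Their preimages under $h$ have diameter $o(1)$ as $t\to\infty$. So $\psi\circ h^{-1}$ oscillates by $o(1)$ on each of these cells, and their union has bounded measure. Outside these cells, $\psi\circ h^{-1}$ is supported over the images of points that are not good. Hence
\[
\int\dist(\psi\circ\beta(g,y)^{-1},W)^2\,dm(y)\le C_\psi\,\eps+o(1)
\]
uniformly in $|g|\le t$. As $\eps$ is arbitrary, $\psi$ is slow.
\end{proof}

By Theorem \ref{B}, $L^2(\Fr(M),\tilde\nu)$ is a sum of finite-dimensional representations. If $\{\psi_i\}$ is an orthonormal basis of one of them, then $\sum|\psi_i|^2$ is invariant and integrable. So there is an invariant set $Z\subset\Fr(M)$ of finite positive measure.

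The closure $K$ of $\Gamma$ in the unitary group of $L^2(Z)$ is a compact metrizable group of measure-preserving transformations. Realize it by a point action and take the orbit map of a typical point. This gives a measurable map
\[
\Phi\colon K\to\Fr(M),\qquad\Phi(\gamma g)=\gamma\Phi(g)\quad\text{for all }\gamma\in\Gamma\text{ and almost all }g\in K.
\]
Let $\Phi_0\colon K\to M$ be its projection to $M$. By Corollary \ref{tau}, the action of $\Gamma$ on $L^2_0(K)$ has a spectral gap.

\subsection{The dimension of the compact orbit}
For $k\in K$ put $\Delta_k(g)=\Phi_0(gk)-\Phi_0(g)$. The map $k\mapsto\Delta_k$ is continuous into $L^1(K)$. So $K_0=\{k:\Delta_k=0\}$ is a closed subgroup, and $\Delta_k$ depends only on $kK_0$. If $k\notin K_0$, then $\Delta_k\ne0$ almost everywhere, by ergodicity of $\Gamma$ on $K$.

Project $\Delta_k(g)$ orthogonally to $T_{\Phi_0(g)}M$, and let $v_k(g)\in\R^d$ be its coordinates in the frame $\Phi(g)$. Let $v(k)\in\R^d$ be the coordinatewise lower median of $v_k$. Then $v=0$ on $K_0$, and $v(k)\to0$ as $kK_0\to K_0$.

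\begin{lemma}\label{additive}
As $kK_0\to K_0$ with $k\notin K_0$, we have $v(k)\ne0$ and $v_k=v(k)+o(|v(k)|)$ in measure. As $k,k'\to1$,
\begin{equation}\label{add}
v(kk')=v(k)+v(k')+o\bigl(|v(k)|+|v(k')|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ be a generator of $\Gamma$. We have $\Delta_k\to0$ in measure, and $D s$ carries $\Phi(g)$ to $\Phi(sg)$. By Taylor's formula, $v_k(sg)=v_k(g)+o(|v_k(g)|)$ in measure.

Let $r_k$ be a median of $|v_k|$; it is positive for $kK_0$ near $K_0$. Consider $\log(|v_k|/r_k)$, truncated to $[-1,1]$, and the coordinates of $v_k/|v_k|$. These bounded functions are asymptotically $\Gamma$-invariant in $L^2$. By the spectral gap they are asymptotically constant, and the first has median zero. This proves the first assertion.

For \eqref{add}, use $\Delta_{kk'}(g)=\Delta_k(g)+\Delta_{k'}(gk)$ and the fact that $\Phi(gk)\to\Phi(g)$ in measure as $k\to1$.
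\end{proof}

Fix a small compact neighborhood $\mathcal U$ of the base point in $K/K_0$. For $k\in\mathcal U$, Lemma \ref{additive} gives $|\Delta_k|\le C|v(k)|$ on a set of measure at least $1/2$. By continuity of $k\mapsto\Delta_k$, it follows that $|v|$ is bounded below on each compact subset of $\mathcal U$ that omits the base point.

\begin{lemma}\label{lie}
The space $K/K_0$ is a homogeneous space of a compact Lie quotient of $K$, of dimension at most $d$.
\end{lemma}

\begin{proof}
By \eqref{add}, the identity has a neighborhood on which $v$ is bounded and $|v(k^2)|\ge\frac32|v(k)|$. Every subgroup inside this neighborhood lies in $K_0$. By the Peter--Weyl theorem there are arbitrarily small closed normal subgroups $K'$ such that $K/K'$ is a Lie group. This proves the first assertion. Put $e=\dim K/K_0$.

Fix $0<\eps<1/10$. Choose $K'$, and a ball about the identity in $K/K'$, so that \eqref{add} holds with constant $\eps$ on the preimage of this ball. The sets $B_r=\{k\in\mathcal U:|v(k)|\le r\}$ are neighborhoods of the base point, and they shrink to it as $r\to0$.

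Let $r$ be small, and let $k,k'$ be representatives near $1$ of points of $B_r$. If $|v(k)-v(k')|\le\eps r$, then \eqref{add} gives $|v(k^{-1}k')|\le3\eps r$. So $B_r$ is covered by $(C_d/\eps)^d$ translates of $B_{3\eps r}$. Iterating, we get
\[
\vol(B_r)\ge c\,r^{d'},\qquad d'=d\,\frac{\log(C_d/\eps)}{\log(1/(3\eps))}.
\]

A point at small distance $s$ from the base point is represented by a lift $k$ of $\exp\zeta$, where $\zeta$ lies in a fixed complement of the Lie algebra of $K_0/K'$ and $|\zeta|\asymp s$. Squaring $k$ a total of $\log_2(1/s)+O(1)$ times brings it to a fixed distance from the base point, where $|v|$ is bounded below. Each squaring multiplies $|v|$ by at most $2+2\eps$. Hence $|v(k)|\ge cs^{\alpha}$ with $\alpha=\log_2(2+2\eps)$, and so $\vol(B_r)\le Cr^{e/\alpha}$.

Comparing the two bounds gives $e\le\alpha d'$. Now let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
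Since $d<d(\Gamma)$, Lemma \ref{lie} shows that $K/K_0$ is finite. Thus $\Phi_0$ is almost everywhere equal to a point $z$ on the open subgroup $K_0$. The preimage $\Gamma_0\subset\Gamma$ of $K_0$ has finite index, fixes $z$, and preserves a probability measure on the frames at $z$. So $D_z\Gamma_0$ has compact closure.

If this closure were infinite, it would have an orbit of positive dimension on a sphere $S^{d-1}$. Inducing from $\Gamma_0$ to $\Gamma$ would give $d(\Gamma)\le d-1$. Hence a finite-index subgroup $\Gamma_1$ fixes $z$ with trivial derivative. This subgroup is finitely generated and has finite abelianization \cite{Mar}. By Thurston's stability theorem \cite{Thu}, it acts trivially on the connected manifold $M$. \qed

\section{Actions in which a factor is not ergodic}\label{secfactor}

In this section the action is $C^\infty$ and preserves a smooth volume. We fix a typical ergodic component $\nu$ of the volume and put $\mu=m\times\nu$.

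\begin{proposition}\label{factor}
Let $G=G_1\times G_2$ with $G_1$ simple, and let $U_1$ be a maximal unipotent subgroup of $G_1$. If $G_2$ is not ergodic on $(X,\mu)$, then $\dim M\ge2\dim U_1$.
\end{proposition}

\subsection{Preliminaries}\label{prelim}
Let $Y$ be the space of $G_2$-ergodic components of $\mu$. It is a nontrivial ergodic probability $G_1$-space, which we realize as a compact metrizable $G_1$-space. The quotient map $\varphi\colon X\to Y$ satisfies $\varphi(gx)=g_1\varphi(x)$ on a $G$-invariant conull set. By Borel's density theorem, the Lie algebra of almost every stabilizer in $Y$ is an ideal. Hence these stabilizers are discrete.

Choose regular elements $a_1\in A_1$ and $b\in A_2$, with expanding horospherical subgroups $U_1$ and $U_2$. Put $U=U_1U_2$ and
\[
E=\bigoplus_{\chi(b)=0,\ \chi(a_1)>0}E^\chi,\qquad E^{uu}=\bigoplus_{\chi(b)>0}E^\chi.
\]
We will show that $\dim E\ge\dim U_1$. The same inequality for $a_1^{-1}$ then proves the proposition.

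Let $a=a_1b^j$ with $j$ a large integer. The fiberwise unstable bundle of $a$ is then $E^u=E\oplus E^{uu}$. Moreover, some $w\ge0$ is at least every exponent of $a$ on $E$ and is less than every exponent of $a$ on $E^{uu}$.

We use the following facts from Pesin theory \cite{LS,LY}. The bound \eqref{height} makes them valid on $X$ when $\Gamma$ is non-uniform; see \cite{BRHWa,BRHWb}.
\begin{enumerate}
\item[(P1)] Almost every $x$ has a fiberwise unstable manifold $W(x)$ for $a$, tangent to $E^u$. The conditional measures of $\mu$ along these manifolds are equivalent to Lebesgue measure. The full unstable manifold of $x$ is $U\cdot W(x)$.
\item[(P2)] There is a measurable partition $\eta$ of $G/\Gamma$ into uniformly bounded pieces of $U$-orbits, with normalized Haar measures as conditional measures. It is refined by $a^{-1}\eta$, and $H(a^{-1}\eta\mid\eta)<\infty$.
\item[(P3)] There is a measurable partition $\xi$ of $X$ that refines $\eta$ and is subordinate to full unstable manifolds. The partitions $a^{-n}\xi$ increase to the partition into points, and $H(a^{-1}\xi\mid\xi)=h_\mu(a)<\infty$.
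\end{enumerate}
We may take $a_1$ and $b$ in fixed countable sets. ``Typical'' means that (P1) holds for all the resulting elements $a$.

\subsection{Polynomials on unstable manifolds}
Let $\delta^t$ act on $E^\chi\subset E^u$ as multiplication by $e^{t\chi(a)}$. We use the normal form theorem of Kalinin and Sadovskaya \cite{KaSa}; see also \cite{Mel}. It gives a measurable family of $C^\infty$ diffeomorphisms $\Psi_x\colon E^u(x)\to W(x)$, with $\Psi_x(0)=x$ and $D_0\Psi_x=\mathrm{Id}$, such that
\begin{equation}\label{nf}
\Psi_{a^{-n}x}^{-1}\circ a^{-n}\circ\Psi_x=R_{n,x}\circ\delta^{-n}.
\end{equation}
Here $R_{n,x}$ is a polynomial map commuting with $\delta$, and the coefficients of $R_{n,x}^{\pm1}$ are at most $e^{o(n)}$.

Give the coordinates on $E^\chi$ the weight $\chi(a)$. Let $\Pol_x$ be the space of functions $p$ on $W(x)$ such that $p\circ\Psi_x$ is a polynomial of weighted degree at most $w$. These polynomials involve only the coordinates on $E$, and they include all the linear ones.

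\begin{lemma}\label{coherent}
There is a conull set with the following property. If $x,y$ belong to it, $g\in AU$ and $y\in gW(x)$, then $\Pol_y\circ g=\Pol_x$.
\end{lemma}

\begin{proof}
Fix $k$ so large that every monomial of degree $k$ has weight greater than $w$. Fix a set $\Lambda$ of measure greater than $1/2$, lying over a compact subset of $G/\Gamma$, on which the charts $\Psi_x^{\pm1}$ have uniformly bounded $C^k$ norms near the base point. For a smooth function $p$ on $W(x)$ put $p_n=p\circ a^n\circ\Psi_{a^{-n}x}$.

If $p\in\Pol_x$, then by \eqref{nf} the $C^k$ norm of $p_n$ on a fixed ball about $0$ is at most $e^{wn+o(n)}$. Conversely, suppose that this bound holds on some ball for infinitely many $n$. Differentiate $p\circ\Psi_x=p_n\circ R_{n,x}\circ\delta^{-n}$ at any given point. A partial derivative of order at most $k$ and of weight $w'$ is bounded by $e^{(w-w')n+o(n)}$, so it vanishes if $w'>w$. Hence $p\in\Pol_x$.

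If $x$ and $y$ are Birkhoff generic for $\Lambda$, there are infinitely many $n$ with $a^{-n}x,a^{-n}y\in\Lambda$. The elements $a^{-n}ga^n$ are bounded, and the distance in the leaf from $a^{-n}gx$ to $a^{-n}y$ tends to zero. So at these times the maps $\Psi_{a^{-n}y}^{-1}\circ(a^{-n}ga^n)\circ\Psi_{a^{-n}x}$ are bounded in $C^k$ on a fixed ball. The characterization above gives $\Pol_y\circ g\subset\Pol_x$, and the two spaces have the same dimension.
\end{proof}

Let $\cV_x$ be the dual of $\Pol_x/\R$. Define $\ev_x\colon W(x)\to\cV_x$ by $\ev_x(y)(p)=p(y)-p(x)$. Its image $N_x$ is the graph of a polynomial map over $E(x)$, so it is a closed submanifold of dimension $\dim E$. The fibers of $\ev_x$ are the strong unstable manifolds tangent to $E^{uu}$, which are the fiberwise unstable manifolds of $b$.

By Lemma \ref{coherent}, there is a linear cocycle $L(g,x)\colon\cV_x\to\cV_{gx}$ over $AU$ with $\ev_{gx}\circ g=L(g,x)\circ\ev_x$. Moving the base point within $W(x)$ changes $\ev_x$ by a translation.

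A polynomial in $\Pol_x$ is determined by its $k$-jet at $x$. So $\cV$ is an $A$-invariant subquotient of the dual of the bundle of $k$-jets of functions on the fibers of $X$. With the induced norms, the $A$-cocycle $L$ is log-integrable. Filtering $\Pol_x$ by order of vanishing at $x$ shows that its Lyapunov functionals are sums of those on $E$. In particular, they all vanish at $b$.

Let $\cV=\bigoplus\cV^i$ be the Oseledets splitting for $a_1$. The element $a$ has a single exponent $\lambda_i$ on $\cV^i$. The splitting is invariant under $A$ and $U_2$, since these groups commute with $a_1$. Choose measurable orthonormal frames of the bundles $\cV^i$. From now on $\cV$ is a fixed vector space, and the cocycle of $AU_2$ takes values in $\mathsf L=\prod\GL(\cV^i)$. Let $\tau\in\mathsf L$ be the central element acting on $\cV^i$ by $e^{\lambda_i}$. By Kingman's theorem,
\begin{equation}\label{small}
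\int\ell\bigl(\tau^{-T}L(a^T,x)\bigr)\,d\mu=o(T),\qquad\int\ell\bigl(L(b^{t},x)\bigr)\,d\mu=o(|t|).
\end{equation}

\subsection{Sceneries}
The map $\varphi$ is $b$-invariant. By Hopf's argument it is constant along unstable manifolds of $b$ on a conull set. By (P1), for almost every $x$ it therefore descends to a measurable map $\varphi_x\colon N_x\to Y$, defined up to Lebesgue null sets.

We call $s(x)=(N_x,\varphi_x)$ the \emph{scenery} at $x$. It is recorded by a Radon measure on $\cV\times Y$, namely the image of the Riemannian volume of $N_x$ under the graph map. Thus $s$ is a random variable with values in a standard Borel space. The group $\Aff(\cV)\times G_1$ acts on sceneries by
\[
(h,g_1)(N,\psi)=(hN,\,g_1\circ\psi\circ h^{-1}).
\]
We write $h$ for $(h,1)$. By construction,
\begin{equation}\label{eqv}
s(gx)=(L(g,x),g_1)\,s(x)\qquad\text{for }g\in AU_2.
\end{equation}
Similarly, for $x,x'$ in a conull set, $u_1\in U_1$ and $u_2\in U_2$,
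\begin{equation}\label{leaf}
x'\in u_1u_2W(x)\quad\Longrightarrow\quad s(x')\in(\Aff(\cV),u_1)\,s(x).
\end{equation}

Let $S(x)$ be the stabilizer of $s(x)$ in $\Aff(\cV)\times U_1$. It is a closed subgroup. Its projection $S'(x)\subset U_1$ is an immersed Lie subgroup with countably many components.

\begin{lemma}\label{stab}
For almost every $x$, we have $\dim S'(x)\le\dim E$.
\end{lemma}

\begin{proof}
The group $S(x)$ acts smoothly on $N_x$. After changing $\varphi_x$ on a null set, we may assume that it is strictly equivariant on an invariant conull set \cite[Proposition B.5]{Zbook}. Choose $z$ in this set such that $\varphi_x(z)$ has discrete stabilizer in $G_1$.

The stabilizer of $z$ has codimension at most $\dim N_x=\dim E$ in $S(x)$. So its projection to $U_1$ has codimension at most $\dim E$ in $S'(x)$. That projection fixes $\varphi_x(z)$, so it has dimension zero.
\end{proof}

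It remains to show that $S'(x)$ cannot have positive codimension in $U_1$ almost everywhere. If it did, the scenery would reveal a definite amount of information about the orbit in $G/\Gamma$. We now show that it reveals almost none.

\subsection{Sceneries carry little information about $G/\Gamma$}
The frames chosen above could themselves encode information, so we perturb them at random. Let $\omega_j$, $j\in\Z$, be independent of each other and of $x$, each uniformly distributed in a fixed compact neighborhood of the identity in $\mathsf L$.

Fix a large integer $T$. Let $f$ be the product of $a^T$ and the shift, acting on $\hat X=X\times\mathsf L^\Z$. Put
\[
\sigma_j=\omega_j\,s(a^{jT}x),
\]
and let $\cZ$ be the $f$-invariant $\sigma$-algebra generated by all the $\sigma_j$. We write $I$ for mutual information. For a partition $\cQ$ put $\cQ_i^j=\bigvee_{l=i}^jf^{-l}\cQ$. Also put $\xi_n=f^{-n}\xi$ and $\eta_n=f^{-n}\eta$.

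Call a finite partition $\cP$ of $G/\Gamma$ \emph{regular} if $m\{y:\cP(gy)\ne\cP(y)\}=O(|g|)$ as $g\to1$. Partitions whose boundaries are compact and piecewise smooth are regular. So an increasing sequence of regular partitions generates the Borel $\sigma$-algebra.

We will use the following bound. Suppose $\omega$ is distributed as $\omega_0$ and is independent of a random variable $Z$, and $L$ is an $\mathsf L$-valued function of $Z$. Then
\begin{equation}\label{channel}
I(Z;\omega L)\le C\bigl(1+\mathbb E\,\ell(L)\bigr).
\end{equation}
Indeed, the left side is at most the mean relative entropy of the conditional law of $\omega L$ with respect to any fixed law on $\mathsf L$. Take the law whose Haar density is proportional to $e^{-C\ell}$, with $C$ large.

\begin{lemma}\label{info1}
There is a function $\kappa(T)=o(T)$ such that, for every regular $\cP$,
\[
I(\cP_0^n;\sigma_0,\dots,\sigma_n)\le\kappa(T)\,n+o(n).
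\]
\end{lemma}

\begin{proof}
By \eqref{eqv}, $\sigma_j=(M_j,a_1^T)\sigma_{j-1}$, where $M_j=\omega_jL(a^T,a^{(j-1)T}x)\omega_{j-1}^{-1}$. By the chain rule for information,
\[
I(\cP_0^n;\sigma_0,\dots,\sigma_n)\le I(\cP_0^n;\sigma_0)+\sum_{j=1}^nI(x,\omega_0,\dots,\omega_{j-1};M_j).
\]
Apply \eqref{channel} to $\tau^{-T}M_j$, using that $\tau$ is central. By \eqref{small}, each term of the sum is at most a constant $\kappa(T)=o(T)$. It remains to prove that $I(\cP_0^n;\sigma_0)=o(n)$.

Let $t=C_1n$, where the integer $C_1$ will be chosen below. Let $u=b^tu_0b^{-t}$, with $u_0$ uniform in the unit ball of $U_2$ and independent of $(x,\omega_0)$. The pair $(\cP_0^n(ux),\omega_0s(ux))$ has the same law as $(\cP_0^n(x),\sigma_0)$. Also $\omega_0s(ux)=M_0s(x)$ with $M_0=\omega_0L(u,x)$. Hence
\begin{equation}\label{split}
I(\cP_0^n;\sigma_0)\le I(\cP_0^n(ux);x)+I(\cP_0^n(ux);M_0\mid x).
\end{equation}

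Consider the second term. We have
\[
L(u,x)=L(b^t,u_0b^{-t}x)\,L(u_0,b^{-t}x)\,L(b^{-t},x).
\]
The law of the middle factor does not depend on $t$. So by \eqref{small}, for each $\eps>0$ the event $\ell(L(u,x))\le\eps t$ has probability tending to $1$. Condition on whether this event occurs. On the event use \eqref{channel}, and on its complement use $H(\cP_0^n)\le(n+1)\log\#\cP$. The second term is then at most $C\eps t+o(n)$, so it is $o(n)$.

The first term depends only on the image $y$ of $x$ in $G/\Gamma$. Let $g$ be an independent random element of the ball of radius $e^{-C_0n}$ in $G$, with a smooth density obtained by rescaling a fixed bump function. If $C_0$ is large, regularity of $\cP$ gives $\cP_0^n(guy)=\cP_0^n(uy)$ with probability tending to $1$. By Fano's inequality we may replace $\cP_0^n(uy)$ with $\cP_0^n(guy)$, at a cost of $o(n)$.

For an atom $q$ of $\cP_0^n$, put $\psi_q(y)=\mathbb E\,1_q(gy)-m(q)$. Then $\|\psi_q\|_*^2\le e^{Cn}m(q)$. For independent copies $u,u'$, we have $|u'u^{-1}|\ge ct$ outside an event of probability $e^{-ct}$, for some $c>0$. So by Theorem \ref{basegap}, $\|\mathbb E\,\psi_q(u\,\cdot)\|_2^2\le e^{Cn-c't}m(q)$ for some $c'>0$. Relative entropy is bounded by the $\chi^2$-divergence, and therefore
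\[
I(\cP_0^n(guy);y)\le\sum_q\frac{\|\mathbb E\,\psi_q(u\,\cdot)\|_2^2}{m(q)}\le(\#\cP)^{n+1}e^{Cn-c't}.
\]
This tends to $0$ if $C_1$ is large.
\end{proof}

The next lemma shows that knowing the unstable manifold as well does not help.

\begin{lemma}\label{info2}
For every regular $\cP$, we have $I(\cP_0^n;\xi\vee\cZ)\le\kappa(T)\,n+o(n)$.
\end{lemma}

\begin{proof}
Put $h=H(\xi_1\mid\xi)=h_\mu(a^T)$, and fix $\eps>0$. We first show that every finite partition $\cR$ of $\hat X$ satisfies
\begin{equation}\label{past}
I(\cR_0^n;\xi)=o(n).
\end{equation}
Up to a small Rokhlin distance, $\cR$ is refined by the product of a finite partition of $X$ and one of $\mathsf L^\Z$. Since $\omega$ is independent of $x$, we may assume that $\cR$ is a partition of $X$. Refining it, we may assume that $H(\xi_1\mid\xi\vee\cR)\le\eps$. Then $H(\xi_n\mid\xi\vee\cR_0^n)\le\eps n$, so $H(\cR_0^n\mid\xi)\ge(h-\eps)n$. On the other hand, $H(\cR_0^n)\le hn+o(n)$. This proves \eqref{past}.

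By martingale convergence, there are a finite $\sigma_0$-measurable partition $\cQ$ and an integer $k$ such that
\[
H(\xi_1\mid\xi\vee\cQ_{-k}^k)\le H(\xi_1\mid\xi\vee\cZ)+\eps,\qquad H(\cP\mid\xi_k)\le\eps.
\]
Put $\bar\cQ=\cQ_{-k}^{n+k}$. The chain rule gives
\[
I(\cP_0^n;\xi\vee\cZ)\le I(\cP_0^n;\bar\cQ)+I(\cP_0^n\vee\bar\cQ;\xi)+I(\cP_0^n;\cZ\mid\xi\vee\bar\cQ).
\]
The first term is at most $\kappa(T)n+o(n)$, by Lemma \ref{info1} and stationarity. The second is $o(n)$ by \eqref{past}. The third is at most
\[
H(\cP_0^n\mid\xi_{n+k})+H(\xi_{n+k}\mid\xi\vee\bar\cQ)-H(\xi_{n+k}\mid\xi\vee\cZ).
\]
Here $H(\cP_0^n\mid\xi_{n+k})\le\eps(n+1)$. Expanding one step at a time, and using that $\cZ$ is invariant, we get
\begin{align*}
H(\xi_{n+k}\mid\xi\vee\bar\cQ)&\le nH(\xi_1\mid\xi\vee\cQ_{-k}^k)+kh,\\
H(\xi_{n+k}\mid\xi\vee\cZ)&\ge nH(\xi_1\mid\xi\vee\cZ).
\end{align*}
So the third term is at most $2\eps n+O(1)$. As $\eps$ is arbitrary, the lemma follows.
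\end{proof}

\subsection{Proof of Proposition \ref{factor}}
Suppose that $\dim E<\dim U_1$. By Lemma \ref{stab}, $\dim S'(x)<\dim U_1$ almost everywhere.

Choose a regular $\cP$ with $H(\eta_1\mid\eta\vee\cP)\le1$. Then $H(\eta_n\mid\eta\vee\cP_0^n)\le n$. Since $\xi$ refines $\eta$, Lemma \ref{info2} gives
\begin{equation}\label{upper}
I(\eta_n;\xi\vee\cZ\mid\eta)\le(\kappa(T)+1)\,n+o(n).
\end{equation}

We now bound the same quantity from below. Let $(x,\omega)$ and $(x',\omega')$ be typical points of one atom of $\xi\vee\cZ$, and write $x'\in u_1u_2W(x)$. We have $\omega_0s(x)=\omega_0's(x')$, so \eqref{leaf} gives $u_1\in S'(x)$. Project the conditional measure of this atom to the corresponding atom of $\eta$, and call the result $p$. We have shown that $p$ is carried by countably many proper submanifolds of a $U$-orbit. Choose a finite union $Z$ of compact pieces of these submanifolds with $p(Z)\ge1/2$.

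Let $q$ be the normalized Haar measure on the same atom of $\eta$. The atoms of $\eta_n$ have diameter at most $Ce^{-c_0Tn}$ in $U$, where $c_0>0$ depends only on $a$. So the union of the atoms that meet $Z$ has $q$-measure $O(e^{-c_0Tn})$ and $p$-measure at least $1/2$. Hence the relative entropy of $p$ with respect to $q$ on the partition $\eta_n$ is at least $\frac12c_0Tn-O(1)$.

The mean of this relative entropy is the left side of \eqref{upper}. By Fatou's lemma, $\frac12c_0T\le\kappa(T)+1$. This is false for large $T$, because $\kappa(T)=o(T)$. Therefore $\dim E\ge\dim U_1$. \qed

\section{Vanishing of exponents}

We now prove Theorem \ref{C}. Let $\nu$ and $\mu$ be as in Section \ref{secfactor}. It suffices to show that the Lyapunov functionals vanish on $A_1$ for each splitting $G=G_1\times G_2$ with $G_1$ simple.

\subsection{The ergodic case}
The next lemma follows the proof of Zimmer's superrigidity theorem for irreducible actions \cite[Chapter 5]{Zbook}.

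\begin{lemma}\label{super}
Suppose that $G_2$ is ergodic on $(X,\mu)$ and that some Lyapunov functional is nonzero on $A_1$. Then $d\ge n(G_1)$. If $d=2$, then the projectivized derivative cocycle of $\Gamma$ over $(M,\nu)$ is measurably cohomologous to $\gamma\mapsto\rho(\gamma_1)$, for a nontrivial homomorphism $\rho\colon G_1\to\PGL(2,\R)$.
\end{lemma}

\begin{proof}
Choose a regular $a_1\in A_1$ that has a negative exponent, and let $V(x)\ne0$ be its fiberwise stable subspace. Let $Q_1$ be the minimal parabolic subgroup of those $g\in G_1$ for which $a_1^nga_1^{-n}$ stays bounded as $n\to+\infty$. By \eqref{height}, the family $V$ is invariant under $Q_1\times G_2$.

For $g\in G_1$ put $F_x(gQ_1)=D g\cdot V(g^{-1}x)$. This defines a measurable map $F_x$ from $G_1/Q_1$ to a Grassmannian of the fiberwise tangent space at $x$. For all $g\in G$,
\begin{equation}\label{Feq}
F_{gx}(g_1\zeta)=D_xg\cdot F_x(\zeta).
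\end{equation}

The action of $\GL(d,\R)$ on the space of such maps has locally closed orbits \cite[Proposition 3.3.1]{Zbook}. Since $G_2$ is ergodic, we can choose measurable frames in which almost every $F_x$ equals one map $F$. Let $Z\subset\GL(d,\R)$ be the algebraic subgroup that fixes the essential image of $F$ pointwise, and let $N$ be its normalizer. By \eqref{Feq}, there is a measurable, hence continuous, homomorphism $\rho\colon G_1\to N/Z$ with $F(g_1\zeta)=\rho(g_1)F(\zeta)$. In the chosen frames, $D_xg\equiv\rho(g_1)$ modulo $Z$.

If $\rho$ is trivial, then $F$ is constant and $V$ is $G_1$-invariant. In that case $g\mapsto\int\log|\det D_xg|_{V(x)}|\,d\mu$ is a homomorphism $G_1\to\R$ that is negative at $a_1$, which is impossible. So $\rho$ is nontrivial. By Levi's theorem the Lie algebra of $G_1$ embeds in $\mathfrak{gl}(d,\R)$, and so $d\ge n(G_1)$.

If $d=2$, the essential image of $F$ is an infinite subset of the projective line, so $Z$ consists of scalars. The last assertion follows by restricting from $G$ to $\Gamma$.
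\end{proof}

\subsection{Dimensions below $n(G_1)$}\label{below}
Suppose that $d<n(G_1)$. If $G_1$ has real rank at least $2$, the exponents vanish on $A_1$ by cocycle superrigidity for $G_1$ \cite{Zbook,FM}. If $G_1$ has rank one, then $n(G_1)\le2\dim U_1$, as the following table shows.
\[
\begin{array}{c|ccccc}
\mathfrak g_1&\mathfrak{sl}(2,\R)&\mathfrak{so}(n,1),\ n\ge3&\mathfrak{su}(n,1),\ n\ge2&\mathfrak{sp}(n,1),\ n\ge2&\mathfrak f_4^{-20}\\\hline
n(G_1)&2&n+1&2n+2&4n+4&26\\
\dim U_1&1&n-1&2n-1&4n-1&15
\end{array}
\]
By Proposition \ref{factor}, $G_2$ is ergodic. By Lemma \ref{super}, the exponents vanish on $A_1$. This proves Theorem \ref{C} when $d<n(G)$.

\subsection{Surfaces}
Let $d=2$. By Section \ref{below}, we need only consider a factor $G_1$ with Lie algebra $\mathfrak{sl}(2,\R)$. By Prasad and Raghunathan \cite{PR}, some maximally split Cartan subgroup of $G$ meets $\Gamma$ in a cocompact lattice. The projection $\Gamma\to G_1$ has finite kernel. So $\Gamma$ contains a subgroup $\Lambda\cong\Z^2$ such that $\gamma_1$ is hyperbolic for every nontrivial $\gamma\in\Lambda$.

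\begin{lemma}\label{hyp}
If some Lyapunov functional of $\mu$ is nonzero on $A_1$, then every nontrivial $\gamma\in\Lambda$ has nonzero Lyapunov exponents $\nu$-almost everywhere on $M$.
\end{lemma}

\begin{proof}
If $G_2$ is ergodic, this follows from Lemma \ref{super} and Poincar\'e recurrence. Otherwise, the space $Y$ of Section \ref{prelim} is a factor of $(M,\nu)$, on which $\gamma$ acts as $\gamma_1$. By the Howe--Moore theorem, $\gamma_1$ is ergodic on $Y$. So $Y$ is a factor of almost every $\gamma$-ergodic component of $\nu$. By Ruelle's inequality, it suffices to show that $\gamma_1$ has positive entropy on $Y$.

Suppose the entropy is zero, and let $u\ne1$ be a unipotent element contracted by $\gamma_1$. Let $\psi$ be a bounded real function on $Y$ that is Lipschitz along $G_1$-orbits. For almost every $c\in\R$, consider the partition determined by $\{\psi>c\}$. By the Borel--Cantelli lemma, the forward itineraries of $y$ and $uy$ agree eventually, for almost every $y$. Since the entropy is zero, the partition is measurable with respect to its own tail. So $u$ preserves $\{\psi>c\}$, and hence $u$ fixes $\psi$. Such functions are dense in $L^2(Y)$. Thus $u$, and with it $G_1$, acts trivially on $Y$, which is a contradiction.
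\end{proof}

If the exponents were nonzero on $A_1$ for a positive measure set of components $\nu$, then Lemma \ref{hyp} would contradict the following fact. It is a special case of work of Katok on commuting maps \cite{Ka96}; we include a proof.

\begin{lemma}
Let $\Lambda\cong\Z^2$ act on a closed surface by area-preserving $C^\infty$ diffeomorphisms. The set $Z$ of points at which every nontrivial element has nonzero exponents has zero area.
\end{lemma}

\begin{proof}
Suppose not, and fix a nontrivial $f\in\Lambda$. Apply Katok's closing lemma \cite{Ka80} to a Pesin set of positive area in $Z$. It gives a hyperbolic periodic orbit $O$ of $f$, with a transverse homoclinic point $q$, such that the closure of $W^s(O)$ meets $Z$ in a set of positive area.

There are only finitely many hyperbolic periodic points of $f$ with given period and given eigenvalues. So a finite-index subgroup $\Lambda_0$ fixes $O$ pointwise and preserves each stable and unstable branch. Linearize a power of $f$ on each stable and unstable curve of $O$. In these coordinates, $h\in\Lambda_0$ acts on the stable curves as multiplication by some $c(h)>0$. Since area is preserved, it acts on the unstable curves by $c(h)^{-1}$.

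If the homomorphism $c$ is injective, there are nontrivial $h_j\in\Lambda_0$ with $c(h_j)\to1$. The homoclinic points $h_jq\ne q$ then converge to $q$ along both curves, which contradicts transversality. So some nontrivial $h$ is the identity on $W^s(O)$, and hence on a subset of $Z$ of positive area. Its derivative is the identity almost everywhere on that subset. This contradicts the definition of $Z$.
\end{proof}

This completes the proof of Theorem \ref{C}, and hence of Theorem \ref{A}.

\end{document}
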